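\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}^{n}}
\newcommand{\CC}{\mathbb{C}^{n}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spann}{span}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Dunkl intertwining operator and its representing measures]{On the Dunkl intertwining operator and its representing measures for arbitrary reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{33C52 (primary), 33C67, 42B10, 60J27 (secondary)}
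\keywords{Dunkl intertwining operator, Dunkl kernel, representing measure, absolute continuity, Harish-Chandra integral, Heckman--Opdam hypergeometric function}

\begin{abstract}
For every finite reflection group $G$ and every positive multiplicity function we express the Dunkl intertwining operator as an integral over the convex hull of $G$, against an explicitly constructed probability measure with positive density. It follows that the representing measure at any point is equivalent to Lebesgue measure on the convex hull of the orbit. This proves the absolute continuity conjecture of R\"osler and de Jeu and identifies the support. We find the exact $L^r$ classes of the densities and obtain the same results for the Heckman--Opdam hypergeometric functions. At regular points of the Dunkl setting we also determine the exact Sobolev regularity, for all nonsingular multiplicities, negative and complex ones included.
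\end{abstract}

\maketitle

\section{Introduction}

In \cite{CS} Castro and Szarek established weighted $L^p$ bounds for maximal operators, square functions, Riesz transforms and multipliers in the Dunkl setting attached to $\mathbb{Z}_2^n$. All their kernel estimates come from a formula expressing the heat kernel through Gaussians integrated over a cube. For positive multiplicities $k_1,\ldots,k_n$ the identity behind it is
\begin{equation}\label{cube}
V_kf(x)=c\int_{[-1,1]^n} f(s_1x_1,\ldots,s_nx_n)\prod_{j=1}^n(1+s_j)(1-s_j^2)^{k_j-1}\,ds,
\end{equation}
where $V_k$ is the Dunkl intertwining operator. The lack of such an identity for other groups is a principal reason why much of Dunkl analysis has been carried out for $\mathbb{Z}_2^n$ only. The cube in \eqref{cube} is the convex hull of the group. We show that, read in this way, the formula has a counterpart for every finite reflection group, and we use it to describe the measures representing $V_k$.

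Let $R\subset\RR$ be a nonempty reduced root system with positive subsystem $R_+$. Let $G$ be the group generated by the reflections $\sigma_\alpha$, $\alpha\in R$, and let $k\colon R\to\mathbb{C}$ be $G$-invariant. The Dunkl operators are
$$
T_vf(x)=\partial_vf(x)+\sum_{\alpha\in R_+}k_\alpha\ip{\alpha}{v}\frac{f(x)-f(\sigma_\alpha x)}{\ip{\alpha}{x}},\qquad v\in\RR.
$$
For $k\ge0$ Dunkl \cite{D91} constructed the degree preserving operator $V_k$ on polynomials satisfying $T_vV_k=V_k\partial_v$ and $V_k1=1$. R\"osler \cite{R99} proved that
$$
V_kf(x)=\int f\,d\mu_x,\qquad x\in\RR,
$$
with probability measures $\mu_x$ carried by the polytopes $P_x=\conv(Gx)$. Her proof does not exhibit these measures.

Integral formulas for $V_k$, or for its restriction to special classes of functions, have been found group by group. We mention the work of Dunkl \cite{D95,D07} on $A_2$ and $B_2$, of De Bie and Lian \cite{DBL} on dihedral groups, and of Sawyer \cite{Saw} and Xu \cite{Xu} on symmetric groups. For general $G$ and $k>0$, Gallardo and Rejeb \cite{GR} showed that $\supp\mu_x$ is $G$-invariant and contains $Gx$. R\"osler and de Jeu \cite{RdJ} conjectured in 2002 that $\mu_x$ is absolutely continuous whenever $k>0$, $x$ is regular and $R$ spans $\RR$. Recently Langen \cite{La} proved this for $k>1/2$ by means of uniform decay estimates for the Dunkl kernel, and he obtained sufficient conditions for differentiability of the density. A general assertion of absolute continuity appears in \cite{Tr}, but the conjecture is treated as open in \cite{La}, and we do not use \cite{Tr}.

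These questions are modelled on symmetric spaces. For the special multiplicities occurring there, the symmetrization of $\mu_x$ is the projection of an orbital measure of a compact group. Its Laplace transform is Harish-Chandra's integral, and its support is $P_x$ by Kostant's convexity theorem \cite{Ko}. For other multiplicities there is no compact group to integrate over.

Our principal result, Theorem~\ref{thm:main}, supplies a substitute. For all $G$ and all $k>0$ we construct a random matrix $A$, independent of $x$, such that $V_kf(x)=\E f(Ax)$, and we prove that the law of $A$ is equivalent to Lebesgue measure on $\conv G$. This settles the conjecture of R\"osler and de Jeu, extends it to singular points, and gives $\supp\mu_x=P_x$. The argument does not use R\"osler's positivity theorem, so it also reproves it. Theorem~\ref{thm:HO} is the corresponding result in the trigonometric theory of Heckman and Opdam. Theorem~\ref{thm:Lr} tells exactly when the densities belong to $L^r$, in both theories. Finally, since \cite{CS} admits negative multiplicities, it is natural to ask what remains without positivity. Then $\mu_x$ is a distribution, and Theorem~\ref{thm:Sob} gives its exact smoothness for regular $x$.

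The starting point is the differential system satisfied by the Dunkl kernel along a ray. This system and its trigonometric version were used for estimates and asymptotics in \cite{dJ,O95,RdJ,Sch,La}. We read it as the Feynman--Kac equation of a random walk on $G$. The matrix $A$ is the time average of the walk, and it depends linearly on the jump times, which is the source of absolute continuity. Occupation laws of this type are known in probability as Markovian stick-breaking measures \cite{DLS}. Algebraic relatives of our formula are the expansion of the Dunkl kernel in resolvents of the group algebra \cite{DDY} and Sahi's positive formula for the nonsymmetric Jacobi polynomials \cite{Sahi}.

Section~\ref{sec:main} states the theorems, reduces the first three of them to properties of one Markov chain, and closes with some consequences. These properties are proved in Section~\ref{sec:rep}. Section~\ref{sec:ker}, which is independent of Section~\ref{sec:rep}, contains the estimates of the Dunkl kernel that lead to Theorem~\ref{thm:Sob}.

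\textbf{Notation.}
The inner product is extended bilinearly to $\CC$, and $\N=\{0,1,2,\ldots\}$. We put
$$
\gamma=\sum_{\alpha\in R_+}k_\alpha,\qquad \B=\conv G\subset\operatorname{End}(\RR),\qquad d(\xi)=\min_{\alpha\in R}|\ip{\alpha}{\xi}|,
$$
so that $P_x=\B x$. A point $\xi$ is regular if $d(\xi)>0$, and the components of the regular set are the chambers. A \emph{flat} is a nonzero subspace which is an intersection of hyperplanes $\alpha^\perp$, $\alpha\in R$; the whole space counts as a flat. For a flat $L$ and $x\in\RR$ let
$$
\gamma_L=\sum_{\alpha\in R_+,\ \alpha\not\perp L}k_\alpha,\qquad
\gamma_L(x)=\sum_{\alpha\in R_+,\ \alpha\not\perp L,\ \alpha\not\perp x}k_\alpha .
$$
The exponent conjugate to $r$ is $r'$, and $H^{s,r}=(1-\Delta)^{-s/2}L^r(\RR)$, with the Euclidean Laplacian and Lebesgue measure. The symbols $\lesssim$ and $\simeq$ denote one-sided and two-sided inequalities up to positive constants, which may depend on $R$, $k$, $x$ and the fixed exponents.

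\section{Preliminaries and main results}\label{sec:main}

A multiplicity function is \emph{nonsingular} if the constants are the only polynomials annihilated by all the $T_v$. This is so whenever $\re k\ge0$. For nonsingular $k$ there is an entire function $E_k$ on $\CC\times\CC$, the Dunkl kernel, such that
\begin{gather}
T_vE_k(\cdot,z)=\ip{v}{z}E_k(\cdot,z),\qquad E_k(0,z)=1,\label{eigen}\\
E_k(x,z)=E_k(z,x)=E_k(gx,gz),\qquad E_k(tx,z)=E_k(x,tz),\label{sym}
\end{gather}
for $g\in G$ and $t\in\mathbb{C}$. It is given by $E_k(\cdot,z)=\sum_mV_k(\ip{\cdot}{z}^m)/m!$. See \cite{O93,DJO} for these facts.

Fix $x\in\RR$ and $z\in\CC$. By \eqref{eigen}, the functions $u_g(t)=E_k(tgx,z)$, $g\in G$, satisfy
\begin{equation}\label{ray}
u_g'(t)=\ip{gx}{z}u_g(t)+\sum_{\alpha\in R_+}\frac{k_\alpha}{t}\big(u_{\sigma_\alpha g}(t)-u_g(t)\big),\qquad t>0.
\end{equation}
This holds for singular $x$ too, since a root orthogonal to $gx$ contributes neither to $T_{gx}$ nor to the sum. Gronwall's inequality for $\sum_g|u_g|^2$ on the interval $[(1+|z|)^{-1},1]$ gives
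$$
|E_k(x,z)|\lesssim(1+|z|)^{C}\exp\big(\max_{g\in G}\re\ip{gx}{z}\big).
$$
By the Paley--Wiener--Schwartz theorem there is a unique distribution $\mu_x$, supported in $P_x$, with $\ip{\mu_x}{e^{\ip{\cdot}{z}}}=E_k(x,z)$. It represents $f\mapsto V_kf(x)$. Its symmetrization $\mu_x^G=|G|^{-1}\sum_g\mu_{gx}$ corresponds in the same way to the Bessel function $J_k(x,z)=|G|^{-1}\sum_gE_k(gx,z)$.

We say that a probability measure \emph{fills} a convex polytope $P$ if the following conditions hold.
\begin{itemize}
\item[$(i)$] It is carried by $P$ and has a density with respect to Lebesgue measure on the affine hull of $P$.
\item[$(ii)$] On each compact subset of the relative interior of $P$, this density is essentially bounded below by a positive constant.
\end{itemize}
Such a measure has support $P$ and is equivalent to Lebesgue measure on $P$. Its image under a linear map fills the image of $P$, by Fubini's theorem and because linear maps take relative interiors onto relative interiors.

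Let $k>0$. Take independent random variables $\alpha_1,\alpha_2,\ldots\in R_+$ and $b_1,b_2,\ldots\in(0,1)$, where $\alpha_j=\alpha$ with probability $k_\alpha/\gamma$ and $b_j$ has density $\gamma b^{\gamma-1}$. Put $t_0=1$, $g_0=I$, $t_j=b_1\cdots b_j$, $g_j=\sigma_{\alpha_j}\cdots\sigma_{\alpha_1}$, and
\begin{equation}\label{defA}
A=\sum_{j=0}^\infty(t_j-t_{j+1})\,g_j\in\B .
\end{equation}
Denote the law of $A$ by $\nu_k$. We can now state the central theorem of the paper.

\begin{thm}\label{thm:main}
Let $k>0$. Then $\nu_k$ fills $\B$, and
\begin{equation}\label{mainf}
E_k(x,z)=\int_{\B}e^{\ip{Ax}{z}}\,d\nu_k(A),\qquad V_kf(x)=\int_{\B}f(Ax)\,d\nu_k(A),
\end{equation}
for all $x\in\RR$, $z\in\CC$ and all polynomials $f$. Consequently, for every $x\in\RR$ the measure $\mu_x$ is the law of $Ax$, and it fills $P_x$.
\end{thm}

In the trigonometric setting $R$ is a crystallographic root system, possibly nonreduced, and $k>0$. With $\rho=\frac12\sum_{\alpha\in R_+}k_\alpha\alpha$, the Cherednik operators are
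$$
\mathcal{D}_vf(x)=\partial_vf(x)+\sum_{\alpha\in R_+}k_\alpha\ip{\alpha}{v}\frac{f(x)-f(\sigma_\alpha x)}{1-e^{-\ip{\alpha}{x}}}-\ip{\rho}{v}f(x).
$$
Opdam \cite{O95} proved that for each $\lambda\in\CC$ there is a unique real analytic function $\mathcal{G}_\lambda$ on $\RR$ with $\mathcal{D}_v\mathcal{G}_\lambda=\ip{\lambda}{v}\mathcal{G}_\lambda$ for all $v$ and $\mathcal{G}_\lambda(0)=1$. Its average over $G$ is the Heckman--Opdam hypergeometric function $\mathcal{F}_\lambda$.

\begin{thm}\label{thm:HO}
Let $k>0$ and $x\in\RR$. There is a unique probability measure $\tau_x$ on $P_x$ such that
$$
\mathcal{G}_\lambda(x)=\int_{P_x}e^{\ip{\lambda+\rho}{y}}\,d\tau_x(y),\qquad\lambda\in\CC,
$$
and this measure fills $P_x$. The same holds for $\mathcal{F}_\lambda$, with the measure $|G|^{-1}\sum_g\tau_{gx}$.
\end{thm}

The next theorem measures the singularities of the densities. Its hypothesis on $P_x$ holds for every $x\ne0$ if $R$ is irreducible and spans $\RR$.

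\begin{thm}\label{thm:Lr}
Let $k>0$ and $1<r<\infty$, and suppose that $P_x$ has nonempty interior. The density of $\mu_x$ belongs to $L^r(\RR)$ if and only if
\begin{equation}\label{cond}
\gamma_L(x)>\frac{\dim L}{r'}\qquad\text{for every flat }L.
\end{equation}
The same criterion holds for $\tau_x$.
\end{thm}

In the last theorem positivity is dropped. Define
$$
s_r=\min_{L}\Big(\re\gamma_L-\frac{\dim L}{r'}\Big),\qquad1\le r\le\infty,
$$
where $L$ runs over all flats.

\begin{thm}\label{thm:Sob}
Suppose that $R$ spans $\RR$, $k$ is a nonsingular complex multiplicity function and $x$ is regular. Let $\mu$ be either $\mu_x$ or $\mu_x^G$.
\begin{itemize}
\item[(a)] $\mu\in L^1(\RR)$ if and only if $s_1>0$.
\item[(b)] For $1<r<\infty$ and $s\in\mathbb{R}$, $\mu\in H^{s,r}$ if and only if $s<s_r$.
\item[(c)] For $N\in\N$, $\mu\in C^N(\RR)$ if and only if $N<s_\infty$.
\item[(d)] $\mu$ is a $C^\infty$ function outside the finitely many hyperplanes $gx+L^\perp$, where $g\in G$ and $L$ is a flat of dimension one.
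\end{itemize}
\end{thm}

Theorems~\ref{thm:main}--\ref{thm:Lr} are instances of one construction. Let $k>0$. Suppose that for $g\in G$ and $\alpha\in R_+$ we are given positive continuous functions $t\mapsto q_t(g,\alpha)$ on $(0,1]$ with
\begin{equation}\label{rates}
\Big|q_t(g,\alpha)-\frac{k_\alpha}{t}\Big|\lesssim1,\qquad0<t\le1.
\end{equation}
Then $q_t(g,\alpha)\simeq1/t$. Put $Q_t(g)=\sum_{\alpha\in R_+}q_t(g,\alpha)$. We define a Markov chain $(t_j,g_j)$ starting at $(1,I)$. Given $(t_j,g_j)=(t,g)$, the pair $(t_{j+1},\alpha_{j+1})$ is drawn with density
\begin{equation}\label{step}
q_s(g,\alpha)\exp\Big(-\int_s^tQ_u(g)\,du\Big),\qquad(s,\alpha)\in(0,t)\times R_+,
\end{equation}
and $g_{j+1}=\sigma_{\alpha_{j+1}}g_j$. The total mass of \eqref{step} is one because $Q_u(g)$ is not integrable at $0$.

Given the past, each of the events $\{t_{j+1}<t_j/2\}$ and $\{\alpha_{j+1}=\alpha\}$ has probability bounded below by a positive constant. Hence, almost surely, $t_j\to0$ and every finite word occurs in the sequence $(\alpha_j)$. In particular, $(g_j)$ almost surely visits every element of $G$. Define $A$ by \eqref{defA}. The next three statements refer to this matrix.

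\begin{pro}\label{pro:FK}
Let $x\in\RR$ and $z\in\CC$. Suppose that functions $u_g\in C[0,1]\cap C^1(0,1]$, $g\in G$, satisfy $u_g(0)=1$ and
$$
u_g'(t)=\ip{gx}{z}u_g(t)+\sum_{\alpha\in R_+}q_t(g,\alpha)\big(u_{\sigma_\alpha g}(t)-u_g(t)\big).
$$
Then $u_I(1)=\E\,e^{\ip{Ax}{z}}$.
\end{pro}

\begin{pro}\label{pro:fill}
The law of $A$ fills $\B$.
\end{pro}

\begin{pro}\label{pro:Lr}
Let $1<r<\infty$ and suppose that $P_x$ has nonempty interior. The density of $Ax$ belongs to $L^r(\RR)$ if and only if \eqref{cond} holds.
\end{pro}

\begin{proof}[Proof of Theorems~\ref{thm:main}--\ref{thm:Lr}]
For $q_t(g,\alpha)=k_\alpha/t$ the density \eqref{step} equals $k_\alpha s^{\gamma-1}t^{-\gamma}$, so the law of $A$ is $\nu_k$. Proposition~\ref{pro:FK} and \eqref{ray} give the first identity in \eqref{mainf}. The second follows by expanding in $z$.

In the trigonometric case fix $x$ and take
$$
q_t(g,\alpha)=\frac{k_\alpha\ip{\alpha}{gx}}{1-e^{-t\ip{\alpha}{gx}}},
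$$
understood as $k_\alpha/t$ when $\ip{\alpha}{gx}=0$. These functions are positive, whatever the sign of $\ip{\alpha}{gx}$, and they satisfy \eqref{rates}. Proposition~\ref{pro:FK} applies to $u_g(t)=\mathcal{G}_\lambda(tgx)$ with $z=\lambda+\rho$. The chain does not depend on $\lambda$, so we may take for $\tau_x$ the law of $Ax$.

A compactly supported measure is determined by its Laplace transform. The remaining assertions therefore follow from Propositions~\ref{pro:fill} and \ref{pro:Lr}.
\end{proof}

We finish the section with some consequences. Written without probability, \eqref{mainf} says that $V_kf(x)$ is the limit, as $m\to\infty$, of
$$
\sum_{\alpha_1,\ldots,\alpha_m\in R_+}k_{\alpha_1}\cdots k_{\alpha_m}\int_{1>t_1>\cdots>t_m>0}f\Big(x+\sum_{j=1}^mt_j(g_j-g_{j-1})x\Big)\,t_m^\gamma\,\frac{dt_1\cdots dt_m}{t_1\cdots t_m}.
$$
By \eqref{split} below, the error is at most $2|x|(\gamma/(\gamma+1))^{m+1}$ times the Lipschitz constant of $f$ on $P_x$. We do not obtain a closed expression for the density of $\nu_k$ in general. For $G=\mathbb{Z}_2^n$ the matrix $A$ is diagonal, so $\nu_k$ is determined by $\mu_{(1,\ldots,1)}$, and we recover \eqref{cube}.

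Inserting \eqref{mainf} into R\"osler's expression for the Dunkl heat kernel \cite{R98}, we find that this kernel is a constant multiple of
$$
t^{-n/2-\gamma}\int_{\B}\exp\Big(-\frac{|x|^2+|y|^2-2\ip{Ax}{y}}{4t}\Big)\,d\nu_k(A).
$$
This is the type of representation used in \cite{CS}. Since $\nu_k$ does not depend on $x$, formula \eqref{mainf} also shows that $V_k$, extended to continuous functions, preserves convexity and does not increase moduli of continuity.

For the symmetric group, $\B$ is the polytope of doubly stochastic matrices, and
$$
J_k(x,y)=\E\exp\Big(\sum_{i,j}(Ah)_{ij}\,y_ix_j\Big),
$$
where $h$ is an independent uniform permutation matrix. This is an integral of Harish-Chandra--Itzykson--Zuber type valid for every $\beta=2k>0$. Our construction also allows different multiplicities to be compared.

\begin{cor}\label{cor:mono}
Let $k>0$. For all $x,y\in\RR$ the function $c\mapsto J_{ck}(x,y)$ is nonincreasing on $(0,\infty)$.
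\end{cor}

\begin{rem}
Suppose that $R$ is irreducible and spans $\RR$, $k>0$ and $x$ is regular. By Schur's lemma, $\sum_{\alpha\in R_+}k_\alpha|\alpha|^{-2}\alpha\otimes\alpha=(\gamma/n)I$. Taking the trace over a flat $L$ gives $\gamma_L\ge(\gamma/n)\dim L$, with equality for $L=\RR$. So, for $1<r<\infty$, the density of $\mu_x$ lies in $L^r$ exactly when $\gamma>n/r'$. It is continuous on $\RR$ exactly when $\gamma>n$.
\end{rem}

\begin{rem}
For $\mathbb{Z}_2^n$, Theorem~\ref{thm:Sob}(a) says that one negative multiplicity already destroys integrability. This is special to products. Let $R=B_n$, $n\ge2$, with real nonsingular multiplicities $k_1$ on the short roots and $k_2>0$ on the long roots. If a generic point of $L$ has $j$ nonzero coordinates, then
$$
\gamma_L\ge jk_1+\Big(\frac{j(j-1)}{2}+2j(n-j)\Big)k_2\ge j\Big(k_1+\frac{n-1}{2}\,k_2\Big),
$$
with equality throughout for the line through $(1,\ldots,1)$. Thus for regular $x$ we have $\mu_x\in L^1$ precisely when $k_1>-(n-1)k_2/2$.
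\end{rem}

\section{Integral representations and their densities}\label{sec:rep}

In this section $k>0$, and $(t_j,g_j)$ is the chain defined by \eqref{step}.

\begin{proof}[Proof of Proposition~\ref{pro:FK}]
Fix $t\in(0,1]$ and $g\in G$, and put
$$
w(s)=\exp\Big((t-s)\ip{gx}{z}-\int_s^tQ_u(g)\,du\Big),\qquad0<s\le t.
$$
Then $w(t)=1$, $w(s)\to0$ as $s\to0$, and $(wu_g)'(s)=w(s)\sum_\alpha q_s(g,\alpha)u_{\sigma_\alpha g}(s)$. Integrating over $(0,t)$ and comparing with \eqref{step}, we obtain
$$
u_g(t)=\E\Big[e^{(t_j-t_{j+1})\ip{g_jx}{z}}u_{g_{j+1}}(t_{j+1})\,\Big|\,(t_j,g_j)=(t,g)\Big].
$$
Iteration gives, for every $m$,
$$
u_I(1)=\E\Big[\exp\Big(\sum_{j<m}(t_j-t_{j+1})\ip{g_jx}{z}\Big)u_{g_m}(t_m)\Big].
$$
The integrand is bounded uniformly in $m$, and $t_m\to0$ almost surely. Dominated convergence completes the proof.
\end{proof}

Both remaining propositions rest on a summation by parts in \eqref{defA}:
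\begin{equation}\label{split}
A=I+\sum_{j=1}^mt_j(g_j-g_{j-1})+Z_m,\qquad
Z_m=\sum_{j>m}(t_j-t_{j+1})(g_j-g_m).
\end{equation}
Note that $\|Z_m\|\le2t_{m+1}$. Fix a word $(\alpha_1,\ldots,\alpha_{m+1})$. By the Markov property, the joint law of $(t_1,\ldots,t_{m+1},Z_m)$, restricted to the event that the chain begins with this word, has the form
\begin{equation}\label{joint}
p(t_1,\ldots,t_{m+1})\,dt_1\cdots dt_{m+1}\,\pi_{t_{m+1}}(dZ).
\end{equation}
Here $\pi_{t_{m+1}}$ is a probability measure which depends on the word and on $t_{m+1}$, but \emph{not} on $t_1,\ldots,t_m$. The function $p$ is a product of factors \eqref{step}, so it is positive and continuous on $\{1>t_1>\cdots>t_{m+1}>0\}$. By \eqref{rates}, there is a constant $C$, independent of $m$ and of the word, such that
\begin{equation}\label{pest}
p(t_1,\ldots,t_{m+1})\le C\,t_{m+1}^\gamma\prod_{j=1}^{m+1}k_{\alpha_j}\theta(t_j),\qquad\theta(t)=\frac1t+C.
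\end{equation}

\begin{proof}[Proof of Proposition~\ref{pro:fill}]
Call a word $(\alpha_1,\ldots,\alpha_{m+1})$ covering if $\{g_0,\ldots,g_m\}=G$. For such a word the affine map
$$
\Phi(t_1,\ldots,t_m)=I+\sum_{j=1}^mt_j(g_j-g_{j-1})
$$
takes $\mathbb{R}^m$ onto the affine hull of $\B$. If $\mathcal{N}$ is a Lebesgue null subset of this hull, then $\Phi^{-1}(\mathcal{N}-Z)$ is null in $\mathbb{R}^m$ for every $Z$. By \eqref{split} and \eqref{joint}, the probability that the chain begins with our word and that $A\in\mathcal{N}$ is zero. There are countably many covering words, and almost surely the chain begins with one of them. So the law of $A$ is absolutely continuous.

For the lower bound fix one covering word and a point $A_0$ in the relative interior of $\B$. This point is a convex combination of $g_0,\ldots,g_m$ with strictly positive coefficients. Hence $A_0=\Phi(t^0)$ for some $t^0$ in the open simplex $\{1>t_1>\cdots>t_m>0\}$. Let $O$ be a closed ball about $t^0$ inside this simplex. Since $\Phi$ is surjective, there is $\varepsilon>0$ such that the image under $\Phi$ of Lebesgue measure on $O$ has density bounded below on the relative $2\varepsilon$-neighborhood of $A_0$.

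Choose $\delta>0$ smaller than both $\varepsilon/2$ and $\min_Ot_m$. On $O\times[\delta/2,\delta]$ the function $p$ has a positive minimum, and there $\|Z_m\|<\varepsilon$. Moreover, $Z_m$ is parallel to the affine hull of $\B$. Restricting \eqref{joint} to this set, we see that the density of $A$ is essentially bounded below on the relative $\varepsilon$-neighborhood of $A_0$. A compactness argument gives condition $(ii)$.
\end{proof}

For Proposition~\ref{pro:Lr} write $x_j=g_jx$ and $v_j=x_j-x_{j-1}$. The vector $v_j$ is a multiple of $\alpha_j$, and it is nonzero exactly when $\ip{\alpha_j}{x_{j-1}}\ne0$. Given a flat $L$, we call $\alpha\in R_+$ an \emph{$L$-exit at $y$} if $\sigma_\alpha y-y\notin L^\perp$, that is, if $\alpha\not\perp L$ and $\alpha\not\perp y$.

\begin{lem}\label{lem:exit}
If $v_1,\ldots,v_j\in L^\perp$, then the multiplicities of the $L$-exits at $x_j$ add up to $\gamma_L(x)$.
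\end{lem}

\begin{proof}
Omitting the steps with $v_i=0$, we can write $x_j=hx$, where $h$ is a product of reflections in roots orthogonal to $L$. The map $h$ fixes $L$ pointwise, permutes the pairs $\pm\alpha$ and preserves $k$. Therefore $\gamma_L(hx)=\gamma_L(x)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:Lr}; necessity]
Fix a flat $L$. By Lemma~\ref{lem:exit} and \eqref{rates}, until the first $L$-exit occurs, the total rate of $L$-exits at time $t$ is at most $\gamma_L(x)/t+C$. So for $0<\delta<1$ the probability that no $L$-exit occurs in $[\delta,1]$ is at least $e^{-C}\delta^{\gamma_L(x)}$. On this event $Ax$ lies in
$$
S_\delta=\{y\in P_x:\operatorname{dist}(y,x+L^\perp)\le2|x|\delta\},
$$
a set of volume $O(\delta^{\dim L})$. If the density of $Ax$ is in $L^r$, then H\"older's inequality shows that its integral over $S_\delta$ is $o(\delta^{\dim L/r'})$ as $\delta\to0$. Hence $\gamma_L(x)>\dim L/r'$.
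\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:Lr}; sufficiency]
Since $P_x$ has interior points and the chain visits all of $G$, the vectors $v_j$ almost surely span $\RR$. Let $j_1<\cdots<j_n=m$ be the indices at which $\dim\spann(v_1,\ldots,v_j)$ increases. Put $j_0=0$ and
$$
L_i=\spann(v_1,\ldots,v_{j_i})^\perp,\qquad0\le i<n.
$$
Then $L_i$ is a flat of dimension $n-i$. The $p_i=j_{i+1}-j_i-1$ steps strictly between $j_i$ and $j_{i+1}$ will be called the $i$th phase. None of them is an $L_i$-exit. Define integers $0=N_0\le N_1\le\cdots\le N_n$ by
$$
t_{j_i}\in I_i=(e^{-N_i-1},e^{-N_i}],\qquad1\le i\le n.
$$

We split the law of $Ax$ according to the word $(\alpha_1,\ldots,\alpha_{m+1})$ and the integers $N_i$. In each piece we use \eqref{joint} and \eqref{pest}, and we enlarge the domain of integration by keeping only the following constraints:
\begin{itemize}
\item $t_{j_i}\in I_i$ for $1\le i\le n$;
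\item the times of the $i$th phase decrease and lie in $(e^{-N_{i+1}-1},e^{-N_i}]$;
\item $t_{m+1}\le e^{-N_n}$.
\end{itemize}
The variables $t_{j_1},\ldots,t_{j_n}$ are now decoupled from the rest.

Freeze the other times and $Z_m$. By \eqref{split}, $Ax$ is a fixed vector plus $\sum_it_{j_i}v_{j_i}$, where $(v_{j_1},\ldots,v_{j_n})$ is one of finitely many bases of $\RR$. The image of the measure $\prod_i\theta(t_{j_i})\chi_{I_i}(t_{j_i})\,dt_{j_i}$ under this map therefore has a density whose $L^r$ norm is at most a constant times
\begin{equation}\label{f1}
e^{(N_1+\cdots+N_n)/r'}=\prod_{i=0}^{n-1}\exp\Big(\frac{\dim L_i}{r'}(N_{i+1}-N_i)\Big).
\end{equation}
By Minkowski's inequality, it remains to integrate in the frozen variables and to sum over the words.

The variables $Z_m$ and $t_{m+1}$ contribute
\begin{equation}\label{f2}
\int_0^{e^{-N_n}}t^\gamma\theta(t)\,dt\lesssim e^{-\gamma N_n}=\prod_{i=0}^{n-1}e^{-\gamma(N_{i+1}-N_i)}.
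\end{equation}
The times of the $i$th phase contribute at most $(N_{i+1}-N_i+1+C)^{p_i}/p_i!$. By Lemma~\ref{lem:exit}, the sum of $k_{\alpha_1}\cdots k_{\alpha_{m+1}}$ over all words with prescribed $L_i$ and $p_i$ is at most $\gamma^{n+1}\prod_i(\gamma-\gamma_{L_i}(x))^{p_i}$. Summing over all $p_i\in\N$, we bound these last two contributions together by a constant times
\begin{equation}\label{f3}
\prod_{i=0}^{n-1}\exp\big((\gamma-\gamma_{L_i}(x))(N_{i+1}-N_i)\big).
\end{equation}
Multiplying \eqref{f1}, \eqref{f2} and \eqref{f3}, we find that the $L^r$ norm of the density of $Ax$ is controlled by
$$
\sum_{L_0\supset\cdots\supset L_{n-1}}\ \sum_{0\le N_1\le\cdots\le N_n}\ \prod_{i=0}^{n-1}\exp\Big(-\Big(\gamma_{L_i}(x)-\frac{\dim L_i}{r'}\Big)(N_{i+1}-N_i)\Big).
$$
The outer sum is finite. Under \eqref{cond}, the inner one is a product of convergent geometric series.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mono}]
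It suffices to show that $J_{ck}(x,y)\le J_k(x,y)$ for $c>1$. In the chain defining $\nu_k$, the numbers $-\log t_j$ are the arrival times of a Poisson process of rate $\gamma$. Let $h$ be uniform on $G$ and independent of the chain, and put $g(s)=g_jh$ for $t_{j+1}<e^{-s}\le t_j$. Then $g(s)$ is a stationary random walk on $G$ which jumps by $\sigma_\alpha$ at rate $k_\alpha$. Thus all the matrices
$$
A_u=\int_0^\infty e^{-s}g(u+s)\,ds,\qquad u\ge0,
$$
have the law of $Ah$, and $\E\,e^{\ip{A_ux}{y}}=J_k(x,y)$.

The walk belonging to $ck$ is $g(cs)$. By Fubini's theorem its matrix is
$$
\int_0^\infty e^{-s}g(cs)\,ds=\frac1c\,A_0+\Big(1-\frac1c\Big)\int_0^\infty A_u\,\frac{e^{-u/c}}{c}\,du.
$$
The right-hand side is an average of the $A_u$, so Jensen's inequality gives the claim.
\end{proof}

\section{Kernel estimates}\label{sec:ker}

This section is devoted to Theorem~\ref{thm:Sob}. We assume that $R$ spans $\RR$, $k$ is nonsingular and $x$ is a fixed regular point. The Dunkl operators depend neither on the lengths of the roots nor on the choice of $R_+$. So we may suppose that $|\alpha|^2=2$ and $\ip{\alpha}{x}>0$ for $\alpha\in R_+$.

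Using principal branches, put
$$
\Pi(\zeta)=\prod_{\alpha\in R_+}\ip{\alpha}{\zeta}^{k_\alpha},\qquad F_z(\zeta)=\Pi(\zeta)E_k(z,\zeta),\quad z\in Gx,
$$
and $F=(F_z)_{z\in Gx}$. These functions are holomorphic where no $\ip{\alpha}{\zeta}$, $\alpha\in R_+$, belongs to $(-\infty,0]$. By \eqref{eigen} and \eqref{sym},
\begin{equation}\label{system}
\partial_vF_z(\zeta)=\ip{z}{v}F_z(\zeta)+\sum_{\alpha\in R_+}k_\alpha\frac{\ip{\alpha}{v}}{\ip{\alpha}{\zeta}}F_{\sigma_\alpha z}(\zeta).
\end{equation}

The first lemma is a quantitative version of the asymptotics of R\"osler and de Jeu \cite{RdJ}. Like theirs, its proof uses a transformation of Levinson type.

\begin{lem}\label{lem:asy}
There exist $K_0>0$ and functions $c_z$, $z\in Gx$, constant on each chamber, such that
$$
\big|e^{-i\ip{z}{\xi}}F_z(i\xi)-c_z(\xi)\big|\lesssim\frac1{d(\xi)},\qquad d(\xi)\ge K_0.
$$
Moreover, $c_x$ is nonzero on at least one chamber.
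\end{lem}

\begin{proof}
For regular $\xi$ the vector $Y(t)=F(it\xi)$ satisfies $Y'=(\Lambda+S/t)Y$. Here $\Lambda$ is diagonal with entries $i\ip{z}{\xi}$, while $S_{z,\sigma_\alpha z}=k_\alpha$ and the other entries of $S$ vanish. Define $B$ by
$$
B_{z,\sigma_\alpha z}=\frac{k_\alpha}{i\ip{\alpha}{z}\ip{\alpha}{\xi}},
$$
again with all other entries zero. Then $\Lambda B-B\Lambda=S$ and $\|B\|\lesssim1/d(\xi)$. Hence $H(t)=e^{-t\Lambda}(I+B/t)Y(t)$ satisfies
$$
H'(t)=t^{-2}e^{-t\Lambda}B(S-I)Y(t).
$$
Choose $K_0$ so that $\|B\|\le1/2$ when $d(\xi)\ge K_0$. As $e^{-t\Lambda}$ is unitary, we then have $|H|\simeq|Y|$ and $|H'|\lesssim|H|/(t^2d(\xi))$ for $t\ge1$. By Gronwall's inequality, applied in both directions, $H(t)$ has a limit $c(\xi)=(c_z(\xi))_z$ as $t\to\infty$, and
\begin{equation}\label{lim}
|c(\xi)|\simeq|F(i\xi)|,\qquad\big|e^{-t\Lambda}Y(t)-c(\xi)\big|\lesssim\frac{|c(\xi)|}{t\,d(\xi)},\qquad t\ge1,\quad d(\xi)\ge K_0.
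\end{equation}

After rescaling, it follows that $h_z^t(\xi)=e^{-it\ip{z}{\xi}}F_z(it\xi)$ converges, locally uniformly on the regular set, to a continuous function $c_z$. By \eqref{system},
$$
\partial_vh_z^t(\xi)=\sum_{\alpha\in R_+}k_\alpha\frac{\ip{\alpha}{v}}{\ip{\alpha}{\xi}}\,e^{-it\ip{\alpha}{z}\ip{\alpha}{\xi}}\,h^t_{\sigma_\alpha z}(\xi).
$$
By the Riemann--Lebesgue lemma, the right-hand side tends to zero in the sense of distributions on each chamber. So $c_z$ is constant on chambers, hence bounded. The asserted estimate is now \eqref{lim} with $t=1$.

Finally, $|\Pi(i\xi)|\simeq|\Pi(ig^{-1}\xi)|$, so \eqref{sym} gives $|c_{gx}(\xi)|\simeq|c_x(g^{-1}\xi)|$. If $c_x$ vanished on every chamber, then so would $c$. By \eqref{lim}, the real analytic function $\xi\mapsto E_k(x,i\xi)$ would vanish on an open set, which contradicts $E_k(x,0)=1$.
\end{proof}

To avoid the walls we pass to the plane $x+i\RR$. For $\re k\ge0$ the next bound is essentially contained in \cite{La}.

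\begin{lem}\label{lem:bound}
We have $|F(x+i\xi)|\lesssim1$ for all $\xi\in\RR$.
\end{lem}

\begin{proof}
The set of real $u$ with $d(\xi+ux)<K_0$ has measure at most $u_0=\sum_{\alpha\in R_+}2K_0/\ip{\alpha}{x}$. Pick $u\in[0,u_0+1]$ outside this set. By Lemma~\ref{lem:asy}, $|F(i\xi+iux)|\lesssim1$.

Let $w$ move along the segments from $iu$ to $1+iu$ and then to $1$. On this path $|\ip{\alpha}{i\xi+wx}|\ge\min(K_0,d(x))$. By \eqref{system}, the function $w\mapsto F(i\xi+wx)$ thus solves a linear system with bounded coefficients on a path of bounded length. Gronwall's inequality finishes the proof.
\end{proof}

Next we decompose the frequency space. Fix a chamber $\mathcal{C}$, with simple roots $\beta_1,\ldots,\beta_n$ and dual basis $e_1,\ldots,e_n$. Write $\xi_j=\ip{\beta_j}{\xi}$ and $\partial_j=\partial_{e_j}$. For $l\in\N^n$ let
$$
\mathcal{Q}_l=\{\xi\in\RR:2^{l_j}\le\xi_j+3\le2^{l_j+2},\ j=1,\ldots,n\},
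$$
and put
$$
|l|=\sum_jl_j,\qquad l^*=\max_jl_j,\qquad l(\alpha)=\max\{l_j:\ip{\alpha}{e_j}\ne0\}.
$$
For each root $\alpha$, the nonzero numbers among the $\ip{\alpha}{e_j}$ have the same sign. Hence
\begin{equation}\label{size}
|\ip{\alpha}{x+i\xi}|\simeq1+|\ip{\alpha}{\xi}|\simeq2^{l(\alpha)},\qquad1+|\xi|\simeq2^{l^*},\qquad\xi\in\mathcal{Q}_l.
\end{equation}

A family $(a_l)_{l\in\N^n}$ of smooth functions will be called \emph{adapted} if $\supp a_l\subset\mathcal{Q}_l$ and
$$
|\partial_1^{m_1}\cdots\partial_n^{m_n}a_l|\le C_m\,2^{-(m_1l_1+\cdots+m_nl_n)},\qquad m\in\N^n,
$$
with $C_m$ independent of $l$. The operators $2^{l_j}\partial_j$ preserve this property. By \eqref{size}, so does multiplication by
\begin{equation}\label{mult}
2^{-l(\alpha)\re b}\ip{\alpha}{x+i\xi}^{b}\qquad\text{or}\qquad2^{-sl^*}(1+|\xi|^2)^{s/2},
\end{equation}
for fixed $\alpha\in R_+$, $b\in\mathbb{C}$ and $s\in\mathbb{R}$.

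The next lemma localizes each piece of $\mu_x$ near the orbit $Gx$. The integration by parts in its proof is an anisotropic form of the moment identities used for Dunkl multipliers, as in \cite{CLWW}. Put
$$
\delta_l(y)=\min_{z\in Gx}\max_j2^{l_j}|\ip{y-z}{e_j}|.
$$

\begin{lem}\label{lem:loc}
Let $(a_l)$ be adapted, and let
$$
\mathcal{I}(a_l;z,y)=\int_{\RR}a_l(\xi)F_z(x+i\xi)e^{-i\ip{y}{\xi}}\,d\xi.
$$
For every $M\in\N$ we have, uniformly in $l\in\N^n$, $z\in Gx$ and $y\in\RR$,
$$
|\mathcal{I}(a_l;z,y)|\lesssim2^{|l|}(1+\delta_l(y))^{-M}.
$$
\end{lem}

\begin{proof}
We use induction on $M$, for all adapted families at once. The case $M=0$ follows from Lemma~\ref{lem:bound}. Integration by parts and \eqref{system} give
$$
\ip{y-z}{e_j}\,\mathcal{I}(a_l;z,y)=-i\,\mathcal{I}(\partial_ja_l;z,y)+\sum_{\alpha\in R_+}k_\alpha\ip{\alpha}{e_j}\,\mathcal{I}\Big(\frac{a_l}{\ip{\alpha}{x+i\,\cdot}};\sigma_\alpha z,y\Big).
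$$
If $\ip{\alpha}{e_j}\ne0$, then $l_j\le l(\alpha)$. So after multiplication by $2^{l_j}$ all the amplitudes on the right are adapted. Given $y$ and $z$, choose $j$ with $2^{l_j}|\ip{y-z}{e_j}|\ge\delta_l(y)$. The estimate for $M$ then implies the estimate for $M+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sob}; sufficiency and part \emph{(d)}]
By \eqref{sym}, $\mu_{gx}$ is the image of $\mu_x$ under $g$, so it is enough to treat $\mu_x$. Since $\mu_x$ has compact support, we may replace it by $\widetilde\mu=e^{\ip{x}{\cdot}}\mu_x$. Note that
$$
\ip{\widetilde\mu}{e^{i\ip{\cdot}{\xi}}}=\Pi(x+i\xi)^{-1}F_x(x+i\xi).
$$

Let $\varphi_{\mathcal{C}}$ be the convolution of the indicator of $\mathcal{C}$ with a fixed mollifier of small support. The $\varphi_{\mathcal{C}}$ add up to one. In the coordinates of $\mathcal{C}$, we have $\xi_j\ge-1$ on $\supp\varphi_{\mathcal{C}}$, and $\partial_j\varphi_{\mathcal{C}}=0$ where $\xi_j>1$. Take $\psi\in C_c^\infty((1,4))$ with $\sum_{m\in\N}\psi(2^{-m}t)=1$ for $t\ge2$. Then
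$$
\varphi_{\mathcal{C},l}(\xi)=\varphi_{\mathcal{C}}(\xi)\prod_{j=1}^n\psi\big(2^{-l_j}(\xi_j+3)\big)
$$
is an adapted family for each $\mathcal{C}$, and $\sum_{\mathcal{C},l}\varphi_{\mathcal{C},l}=1$. Therefore $(1-\Delta)^{s/2}\widetilde\mu=\sum_{\mathcal{C},l}f_{\mathcal{C},l}$ as tempered distributions, where
$$
f_{\mathcal{C},l}(y)=(2\pi)^{-n}\int_{\RR}\frac{\varphi_{\mathcal{C},l}(\xi)(1+|\xi|^2)^{s/2}}{\Pi(x+i\xi)}\,F_x(x+i\xi)\,e^{-i\ip{y}{\xi}}\,d\xi.
$$
By \eqref{mult} and Lemma~\ref{lem:loc},
\begin{equation}\label{piece}
|f_{\mathcal{C},l}(y)|\lesssim2^{\,sl^*+|l|-\sum_{\alpha\in R_+}l(\alpha)\re k_\alpha}\,(1+\delta_l(y))^{-M}.
\end{equation}

For $M>n$, the $L^r$ norm of the last factor is $O(2^{-|l|/r})$. Thus $\|f_{\mathcal{C},l}\|_r\lesssim2^{\omega(l)}$, with
$$
\omega(l)=sl^*+\frac{|l|}{r'}-\sum_{\alpha\in R_+}l(\alpha)\re k_\alpha.
$$
For $1\le m\le l^*$ the space $L_m=\spann\{e_j:l_j\ge m\}$ is a flat, and $l(\alpha)\ge m$ exactly when $\alpha\not\perp L_m$. Consequently
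$$
\omega(l)=\sum_{m=1}^{l^*}\Big(s+\frac{\dim L_m}{r'}-\re\gamma_{L_m}\Big)\le-(s_r-s)\,l^*.
$$
If $1\le r<\infty$ and $s<s_r$, then the series $\sum f_{\mathcal{C},l}$ converges in $L^r$. This proves sufficiency in (a) and (b).

For (c), choose $s$ with $N<s<s_\infty$ and then $r$ with $s-n/r>N$. Since $s_\infty\le s_r$, part (b) and the Sobolev embedding give $\mu_x\in C^N$.

Finally, on a compact set avoiding the hyperplanes in (d) we have $\delta_l(y)\gtrsim2^{l^*}$. A derivative of order $N$ in $y$ only adds a factor $2^{Nl^*}$ in \eqref{piece}. Taking $s=0$ and $M$ large, we see that the series converges uniformly on this set together with all its derivatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sob}; necessity]
Fix a flat $L$, and write $\eta=\eta'+\eta''$ with $\eta'\in L$ and $\eta''\in L^\perp$. Choose a small closed ball $O$ on which
$$
\ip{\alpha}{\eta'}\ne0\quad\text{for }\alpha\not\perp L,\qquad\ip{\alpha}{\eta''}\ne0\quad\text{for }\alpha\perp L.
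$$
Since $R$ spans $\RR$, we have $\eta'\ne0$ on $O$. For $t\ge K\ge1$ put $D\eta=t\eta'+K\eta''$. When $t/K$ is large, $DO$ lies in one chamber, independent of $t$ and $K$, and $d(D\eta)\gtrsim K$ on $O$. Replacing $(L,O)$ by $(gL,gO)$ changes neither $\gamma_L$ nor $\dim L$. So by Lemma~\ref{lem:asy} we may assume that $c_x\ne0$ on this chamber.

For fixed $K$ and $t\to\infty$ we have, uniformly on $O$,
$$
t^{-\gamma_L}K^{\gamma_L-\gamma}\,\Pi(iD\eta)\longrightarrow\Pi_L(\eta)=\prod_{\substack{\alpha\in R_+\\ \alpha\not\perp L}}(i\ip{\alpha}{\eta'})^{k_\alpha}\prod_{\substack{\alpha\in R_+\\ \alpha\perp L}}(i\ip{\alpha}{\eta''})^{k_\alpha}.
$$
The limit is smooth and nonvanishing on $O$. Take $b\in C_c^\infty(O)$ with $\int b/\Pi_L=1$, and define the Schwartz function
$$
\phi_t(y)=\int b(\eta)\,e^{i\ip{y-x}{D\eta}}\,d\eta.
$$
For $K$ large and $z\in Gx$, Lemma~\ref{lem:asy} gives
$$
t^{\gamma_L}K^{\gamma-\gamma_L}\ip{\mu_z}{\phi_t}=c_z\int\frac{b(\eta)}{\Pi_L(\eta)}\,e^{i\ip{D(z-x)}{\eta}}\,d\eta+O(K^{-1})+o(1),\qquad t\to\infty.
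$$
The integral equals one for $z=x$. For $z\ne x$ it is $O(K^{-1})$, because $|D(z-x)|\ge K|z-x|$. Fixing $K$ large enough, we obtain for both $\mu=\mu_x$ and $\mu=\mu_x^G$
\begin{equation}\label{lower}
|\ip{\mu}{\phi_t}|\gtrsim t^{-\re\gamma_L}\qquad\text{for large }t.
\end{equation}

Now suppose that $\mu=(1-\Delta)^{-s/2}f$ with $f\in L^r$, $1\le r<\infty$. Then $\ip{\mu}{\phi_t}=\int f\,\widetilde\phi_t$, where
$$
\widetilde\phi_t(y)=t^{-s}\int b_t(\eta)\,e^{i\ip{D(y-x)}{\eta}}\,d\eta,\qquad b_t(\eta)=t^s(1+|D\eta|^2)^{-s/2}b(\eta).
$$
The functions $b_t$ are bounded in $C_c^\infty(O)$, since $\eta'\ne0$ on $O$. As $\det D\simeq t^{\dim L}$, this gives
$$
\|\widetilde\phi_t\|_{r'}\lesssim t^{-s-\dim L/r'}.
$$
The spectrum of $\widetilde\phi_t$ leaves every compact set as $t\to\infty$, and Schwartz functions with compact spectrum are dense in $L^r$. Hence $\ip{\mu}{\phi_t}=o(t^{-s-\dim L/r'})$. Comparison with \eqref{lower} yields $s<\re\gamma_L-\dim L/r'$. This proves necessity in (a) and (b).

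For (c), let $v$ be the projection onto $L$ of the center of $O$, and take $O$ so small that $\ip{v}{\eta'}\ne0$ on it. If $\mu\in C^N(\RR)$, then $f=\partial_v^N\mu$ is continuous and compactly supported. We repeat the last argument with the uniform norm in place of the $L^r$ norm, and with $(-i\ip{v}{D\eta})^{-N}$ in place of $(1+|D\eta|^2)^{-s/2}$. It gives $\ip{\mu}{\phi_t}=o(t^{-N-\dim L})$, and so $N<\re\gamma_L-\dim L$. As $L$ was arbitrary, the proof is complete.
\end{proof}

\end{document}
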